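\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{notation}{Notation}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\DeclareMathOperator{\Var}{Var}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\bp}{\boldsymbol p}
\newcommand{\bq}{\boldsymbol q}
\newcommand{\bz}{\boldsymbol z}
\newcommand{\bo}{\boldsymbol 0}
\newcommand{\tT}{\widetilde T}
\newcommand{\cE}{\mathcal E}
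\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Brownian transverse increments and KPZ exponents]{Brownian Transverse Increments and the KPZ Exponents in Every Direction for a Lattice Passage-Time Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a passage-time model on $\ZZ^2$ in which paths move left, right or up. Horizontal steps have a fixed cost, and vertical edges carry i.i.d.\ weights from a class of laws that contains every Gamma law of shape at least one. We prove that the transverse increments of the passage time converge to Brownian motion. We deduce that, in every direction, the limit shape has curvature exponent $2$, the fluctuation exponent is $\chi=1/3$, and the wandering exponent is $\xi=2/3$. No hypothesis is made on the limit shape or on the fluctuations. The proof uses no exact solution, no explicit stationary measure, and no shear or rotation invariance.
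\end{abstract}

\subjclass[2020]{Primary 60K35; Secondary 82B43}
\keywords{directed percolation, transverse increments, KPZ exponents}
\maketitle
\tableofcontents

\section{Introduction}

Transverse increments of passage times in the plane are expected to be Brownian, and this is the usual explanation of the exponents $1/3$ and $2/3$. Here we prove both statements for a directed lattice model.

\subsection{The model}

A \emph{path} is a self-avoiding path in $\ZZ^2$ whose steps go left, right or up. Each horizontal step has weight $-1$. The vertical edge from $(x,t-1)$ to $(x,t)$ has weight $\omega(x,t)$; we call it the edge $x$ of \emph{row} $t$. The vertices $(x,t)$, $x\in\ZZ$, form \emph{level} $t$. The \emph{passage time} $T(\bp,\bq)$ is the largest total weight of a path from $\bp$ to $\bq$, and the maximizing path is the \emph{geodesic}. This is the ground state of the solid-on-solid directed polymer. Equivalently, $-T$ is directed first passage percolation (FPP) with horizontal edge-weights $1$ and vertical edge-weights $-\omega$.

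\begin{assumption}\label{asm}
The $\omega(x,t)$ are i.i.d.\ and positive, with a density $\varrho>0$ on $(0,\infty)$. For some $C$ and all $w,s>0$:
\begin{enumerate}
\item[(A1)] $\varrho(w+s)\ge e^{-Cs}\varrho(w)$;
\item[(A2)] $\E(\omega-w)_+\le C\,\PP(\omega>w)$;
\item[(A3)] $\omega$ is a convex increasing function of a standard normal variable.
\end{enumerate}
\end{assumption}

This is the only assumption of the paper. It holds for the exponential law and for all Gamma laws of shape at least one; for (A3) see \cite{vZ}. Geodesics are almost surely unique. For $v\in\RR$ let $\bz_n=(\lfloor vn\rfloor,n)$. The \emph{limit shape} is the concave function $G(v)=\lim_n \E T(\bo,\bz_n)/n$.

\subsection{Heuristics and earlier work}

One expects $T(\bo,\bz_n)$ to fluctuate by $n^\chi$ and the geodesic to wander by $n^\xi$. A curved limit shape leads to $\chi=2\xi-1$ \cite{Cha}. For undirected FPP, Gangopadhyay \cite{Gan} showed that a transverse increment over distance $L$ fluctuates by $L^{\chi/\xi}$, assuming curvature and uniform tail bounds; see also \cite{Ale}. Brownian increments would then give $\xi=2\chi$, and so both exponents. Two things are missing from this argument: the Brownian behavior and the curvature.

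Both are available in solvable models, where the stationary measures are explicit products \cite{Joh,BCS}. Explicit product measures also give the exponents for some models that are not solvable \cite{BKSe}. Without them, much less is known. The papers \cite{AK,BS} approach diffusivity of the increments through negative correlation, and \cite{GK} describes it as an open problem for general growth models. In lattice FPP the variance is $O(n/\log n)$ \cite{BKS,DHS}. In rotationally invariant models it is $O(n^{1-\eps})$ \cite{BSS26,AB}. Strict convexity and differentiability of the limit shape were recently announced for exponential FPP \cite{OAI}, and differentiability was proved for the corner growth model \cite{JRS}.

Our argument has three steps. Let a red and a blue source compete, as in \cite{HP}, and give blue a head start $u$. Moving the blue source one step away amounts to inserting a column of fresh weights along the competition interface. This changes the optimal value only at a \emph{contact}, a place where nearly optimal paths of the two colors merge. The second difference in $u$ of the mean optimal value is also a sum over contacts. So the law of an increment solves a heat equation, with distance in the role of time and with a coefficient that is a local average at a contact. The idea of turning translation invariance into such an identity was suggested by the Gaussian integration by parts of Gu and Quastel \cite{GQ}.

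The second step is the main one. We show that the neighborhood of a contact forgets the sources. The coefficient is then asymptotically constant, and the increments are Brownian.

In the third step, curvature comes out as a consequence. The growth rate is the mean of a local functional of a Brownian motion with drift, so it is smooth in the drift at every small scale.

\subsection{Main results}

\begin{theorem}\label{thm:BM}
The function $G$ is continuously differentiable. For every $v\in\RR$ there is a slowly varying function $\kappa$, bounded away from $0$ and $\infty$, with the following property. If $L\to\infty$ and $L\le n^{2/3-\eps}$ for some $\eps>0$, then
\[
x\longmapsto\frac{T\big(\bo,\bz_n+(\lfloor xL\rfloor,0)\big)-T(\bo,\bz_n)-G'(v)xL}{\sqrt{\kappa(L)L}}
\]
converges in law, locally uniformly, to a standard two-sided Brownian motion.
\end{theorem}

Let $\mathcal W_n$ be the maximum of $|x-vt|$ over the vertices $(x,t)$ of the geodesic from $\bo$ to $\bz_n$. We write $\asymp$ for equality up to bounded positive factors.

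\begin{theorem}\label{thm:KPZ}
For every $v\in\RR$ there is a sequence $\sigma_n$, regularly varying of index $1/3$, such that for large $n$
\[
\Var T(\bo,\bz_n)\asymp\sigma_n^2,\qquad nG(v)-\E T(\bo,\bz_n)\asymp\sigma_n,\qquad \E\mathcal W_n\asymp\sigma_n^2 .
\]
Thus $\chi=1/3$ and $\xi=2/3$ in every direction. Moreover $2G(v)-G(v+s)-G(v-s)=s^{2+o(1)}$ as $s\downarrow0$.
\end{theorem}

\begin{remark}
We do not prove that $\kappa(L)$ or $\sigma_n/n^{1/3}$ converges. The theorems also do not cover the undirected model of \cite{Gan}. We use that passage times are Lipschitz in the horizontal coordinate, and that a single weight can be improved by any fixed amount.
\end{remark}

\begin{notation}
For $|\theta|<1$, the \emph{$\theta$-weight} of a path from $(x,s)$ to $(y,t)$ is its weight plus $\theta(y-x)$, and $T^\theta$ is the corresponding passage time. Put
\[
H_N^\theta(\bp)=\max_y T^\theta(\bp,(y,N)),\qquad F_t(\theta)=H_t^\theta(\bo),\qquad \lambda(\theta)=\lim_{t\to\infty}\E F_t(\theta)/t .
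\]
The maximizer for $H^\theta_N$ is the \emph{$\theta$-geodesic} to level $N$. The limit exists by superadditivity and is finite by a union bound over paths. The function $\lambda$ is convex, and tends to $\infty$ at $\pm1$ because the weights are unbounded. Both $T^\theta$ and $H^\theta_N$ are $2$-Lipschitz in each horizontal coordinate, and we omit integer parts.

The parameter $\theta$ stays in a compact subinterval of $(-1,1)$, which we enlarge slightly when needed. Constants $c,C$ may depend on this interval, on $\varrho$, and on the index $p$ of an $L^p$ norm; such bounds hold for all $p<\infty$. The words \emph{disjoint}, \emph{meets}, \emph{avoids} and \emph{lies in} refer to the vertical edges of a path only.
\end{notation}

\begin{remark}\label{rem:tools}
We use four classical inequalities.
\begin{enumerate}[(i)]
\item Harris \cite{Har}: decreasing events are positively correlated.
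\item BK \cite{BK}: the probability that two families contain disjoint paths of weights at least $a$ and $b$, respectively, is at most the product of the two separate probabilities.
\item Pr\'ekopa \cite{Pre}: if $f$ is a convex function of a Gaussian vector and $A$ is a convex event, then $a\mapsto\PP(f\le a,\,A)$ is log-concave.
\item Ehrhard \cite{Ehr}: such an $f$ has the law of $\mathsf q(g)$, where $g$ is standard normal and $\mathsf q$ is convex and nondecreasing (compare \cite{PV}).
\end{enumerate}
By (A3), passage times are convex increasing functions of independent Gaussians. Given a geodesic and its weights, the other weights are i.i.d.\ conditioned on a decreasing event, which is convex in the Gaussian coordinates.
\end{remark}

\section{Preliminary bounds on the transverse increments}

Let $X_L=H^\theta_N(0,0)-H^\theta_N(L,0)$. It has mean zero. The aim of this section is the following.

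\begin{proposition}\label{prop:diff}
{\rm(a)} For all $L,N\ge1$ and $s\in\RR$ we have $\E e^{sX_L}\le e^{Cs^2L}$.

{\rm(b)} For every $A$ there is $c(A)>0$ such that $\PP(\pm X_L\ge A\sqrt L)\ge c(A)$ whenever $L\ge L_0(A)$ and $N\ge N_0(L)$.
\end{proposition}

The process $B(x)=H_N^\theta(x,t)-H^\theta_N(0,t)$ is independent of the rows up to $t$. By (a) and chaining,
\begin{equation}\label{eq:B}
\Big\|\max_{|x|\le \ell}|B(x)|\Big\|_p\le C\sqrt\ell,\qquad \Big\|\sup_x\big(|B(x)|-\eps|x|\big)\Big\|_p\le C/\eps .
\end{equation}

\subsection{Contacts}

A \emph{system} consists of $\theta$, $N$, and finitely many sources on level $0$. Each source has an initial value and a color, and the red sources are to the left of the blue ones. We add $u\in\RR$ to the blue initial values. The \emph{value} of a path from a source to level $N$ is the initial value plus the $\theta$-weight. Let $V$ be the largest value. The \emph{deficit} of a path is $V$ minus its value. Put $\Phi(u)=\E V$, and let $\Phi^+(u)$ be the same quantity after all blue sources are moved one step to the right. Let $X$ be the best red value minus the best blue value at $u=0$.

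A vertical edge gets the color of the best path that ends with it. For almost every $u$ this is almost surely well defined. We treat the sources as the edges of row $0$. The colors in row $t+1$ are determined by the rows up to $t$. By planarity, in each row the red edges are to the left of the blue ones.

\begin{definition}
There is a \emph{contact} at time $t$ if two paths of deficit at most $20$ use edges of different colors in row $t$ and the same edge in row $t+1$. For $t=N$ the last requirement is dropped. We call this event $\cE_t$. The leftmost such common edge is the \emph{location} of the contact.

The \emph{local data} at time $t$ are the list of triples of edges in rows $t,t+1,t+2$ that are used by a path of deficit at most $C_0$. With each triple we record the least such deficit, the color of its first edge, and the weight of its second edge. Here $C_0$ is a large constant.
\end{definition}

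\begin{lemma}\label{lem:insert}
There are random variables $0\le k_t,k'_t\le C\mathbf 1_{\cE_t}$ such that
\[
\Phi^+(u)-\Phi(u)=\sum_{t=0}^N\E k_t,\qquad \Phi(u+1)+\Phi(u-1)-2\Phi(u)=\sum_{t=0}^N\E k'_t .
\]
For $t\le N-2$ they are translation invariant functions of the local data, and these functions depend only on $\theta$.
\end{lemma}

\begin{proof}
Let $a_t(x)$ be the best value of a path ending with edge $x$ of row $t$. Let $b_t(x)$ be $1$ if this edge is blue and $0$ otherwise. Put
\[
\Psi_t=\E\max_x\big[a_t(x)+H_N^\theta(x+b_t(x),t)\big].
\]
Then $\Psi_0=\Phi^+(u)$ and $\Psi_N=\Phi(u)$. We compute $\Psi_t-\Psi_{t+1}$.

Consider a path that uses edges $x,z$ in rows $t,t+1$ and is optimal up to $x$. Move $x$ to $x+b_t(x)$ and $z$ to $z+b_{t+1}(z)$, keep $a_t(x)$ and all vertical weights, and recompute the two horizontal runs adjacent to $z$. The result is the \emph{displaced value} of the path, and it is within $4$ of the value. Let $M$ be the largest displaced value, and let $M'$ be the largest among paths with $b_t(x)=b_{t+1}(z)$. Since $z$ has the color of its best predecessor, $\Psi_{t+1}=\E M'$.

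Suppose that row $t+1$ has both colors, and let $s$ be its last red edge. The displacement leaves a hole at $s+1$. Fill it with an independent weight $\omega^\circ$. Because $s$ depends only on earlier rows, the new row is again i.i.d.\ and independent of the others. Let $m$ be the best displaced value through the hole, not counting $\omega^\circ$. Then
\begin{equation}\label{eq:step}
\Psi_t-\Psi_{t+1}=\E(M-M')+\E(\omega^\circ-w)_+,\qquad w=M-m .
\end{equation}
If row $t+1$ has one color, the last term is absent. Comparing the hole with $s$ shows that $w\ge-4$.

We have $0\le M-M'\le8$. If $M>M'$, the maximizer has deficit at most $8$ and changes color at $z$. Together with the best path through $z$ it gives a contact.

By (A2) there is $C_1$ for which $n(w)=\E(\omega-w)_+/\PP(w<\omega\le w+C_1)$ is bounded on $[-4,\infty)$. The last term in \eqref{eq:step} is the mean of $n(w)\mathbf 1\{w<\omega^\circ\le w+C_1\}$. In this expression exchange $\omega^\circ$ and $\omega(s,t+1)$, which preserves the law, and then average over $\omega^\circ$. Call the result $k''_t$. If $k''_t>0$, the hole with weight $\omega(s,t+1)$ beats every displaced path that avoids $s$. So the best path through $s$ has deficit at most $8$. Since $s+1$ is blue, $s$ has a blue predecessor within $4$ of the best one, and there is a contact.

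Put $k_t=M-M'+k''_t$ and $k_N=0$. Only paths of deficit at most $C_1+20$ affect $k_t$. The local data show the color of such a path's edge $z$. They also show whether $z=s$, because the best predecessor of $z+1$ is within $4$ of being best for $z$. So $k_t$ is a function of the local data if $C_0=C_1+30$.

For the second formula, telescope $\E\max_x[a_t(x)\pm b_t(x)+H^\theta_N(x,t)]$ in the same way. Each step is the mean of a local quantity in $[0,1]$, which vanishes unless a path of deficit at most $1$ changes color. At $t=N$, the sum of the two maxima minus $2V$ lies in $[0,\mathbf 1_{\cE_N}]$.
\end{proof}

The next lemma bounds the number of contacts by a density of ties. It remains true, with the same proof, if paths are confined to a set of edges and a deterministic function of the endpoint is added to their value.

\begin{lemma}\label{lem:contact}
Let $E$ be an event, and let $E^+$ contain all configurations obtained from $E$ by raising weights by a total of at most $62$. For $t_0\ge1$, let $D$ be the event that the best red path and the best blue path are disjoint in the rows up to $t_0$. Then
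\[
\sum_{t\ge t_0}\PP(\cE_t\cap E)\le C\liminf_{\eps\downarrow0}\eps^{-1}\PP\big(|X-u|\le\eps,\ D,\ E^+\big).
\]
\end{lemma}

\begin{proof}
On $\cE_t\cap E$ let $z$ be the location. Take its best red and best blue predecessors, and let $y$ be the worse of the two. Raise $\omega(z,t+1)$ by $41$; for $t=N$ skip this and compare the best edges of each color in row $N$. By (A1) this loses at most a constant factor of probability.

Let $A_{t,z,y}$ be the resulting set of configurations of the weights other than $\omega(y,t)$. These weights determine the value $w_0$ of $\omega(y,t)$ at which the two predecessors tie, and $\omega(y,t)\in[w_0-20,w_0]$. By (A1) the sum in the lemma is at most $C\sum_{t,z,y}\E[\varrho(w_0);A_{t,z,y}]$.

When $\omega(y,t)=w_0$ there are almost surely exactly two optimal paths. They have different colors, and they first meet at $z$ (for $t=N$ they do not meet). All other paths are worse by some $\eps_0>0$. If $\eps<\eps_0\wedge1$ and $\omega(y,t)\in(w_0,w_0+\eps)$, these two are still the best red and best blue paths. They determine $t,z,y$, so the events
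\[
A_{t,z,y}\cap\{\eps<\eps_0\wedge 1,\ w_0<\omega(y,t)<w_0+\eps\}
\]
are disjoint. They are contained in the event on the right of the lemma. By (A1) their probabilities are at least $c\eps\,\E[\varrho(w_0);A_{t,z,y},\eps<\eps_0\wedge1]$. Sum, and let $\eps\downarrow0$.
\end{proof}

The event $D$ does not depend on $u$, and $X$ is bounded. So Fatou's lemma gives, for continuous $f\ge0$,
\begin{equation}\label{eq:count}
\int f(u)\sum_{t\ge t_0}\PP(\cE_t)\,du\le C\,\E[f(X);D].
\end{equation}
The remaining event $\cE_0$ implies $|X-u|\le20$.

\subsection{Proof of Proposition~\ref{prop:diff}}

Take a red source at $0$ and a blue source at $L$, with initial values zero. Then $X=X_L$ and $\Phi(u)=\E F_N(\theta)+u+\E(X_L-u)_+$. With $m_L=\E e^{sX_L}$ we get
\begin{equation}\label{eq:mgf}
m_{L+1}-m_L=s^2\int e^{su}\big(\Phi^+(u)-\Phi(u)\big)\,du .
\end{equation}
By Lemma~\ref{lem:insert} and \eqref{eq:count}, this is at most $Cs^2m_L$ for $|s|\le1$. Since $|X_L|\le2L$, part (a) follows.

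For (b), let $A_L$ be the event that the two $\theta$-geodesics meet, but not in row $1$. We first show that
\begin{equation}\label{eq:lower}
\int f(u)\big(\Phi^+(u)-\Phi(u)\big)\,du\ge c\,\E[f(X_L);A_L]\qquad\text{for }f\ge0.
\end{equation}
On $A_L$ let $z$, in row $t+1$, be the first common edge, and let $x<y$ be the preceding edges. Set $u=X_L$. Then $x$ is red, $y$ is blue, and they tie as predecessors of $z$. Put $\eta=(1-|\theta|)/4$. Raise the weight of $z$ by $12$, and raise that of $x$ or $y$ by $e\in(0,\eta)$, according to the first case that applies.
\begin{itemize}
\item Some red predecessor $x'>z$ is within $2\eta$ of the tie. Raise $y$. Then $z$ is blue, and the displacement shortens the run from $x'$ to $z$. So $M-M'\ge\eta$.
\item Some blue predecessor $y'<z$ is within $2\eta$ of the tie. Raise $x$. Again $M-M'\ge\eta$.
\item Otherwise $x\le z\le y$. Raise $x$ if $z<y$, and raise $y$ if $z=y$. Then $z$ is $s$ or $s+1$. If the hole is given the weight of $z$, and $z$ is given a weight at most $1$, the hole wins by at least $1$.
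\end{itemize}
Exchanging $\omega^\circ$ with the weight of $z$ in the third case, we see that \eqref{eq:step} is at least $c$ times the probability of the set of configurations produced for the given $u$ and $t$. The map from the old weights and $e$ to the new weights, $u$ and $t$ is injective. Indeed, the two raised edges lie on the optimal path, and $e$ is the gap between the best predecessors of the two colors. The Jacobian is $\pm1$, because $X_L$ has derivative $\pm1$ in the weights of $x$ and $y$. Now (A1) gives \eqref{eq:lower}.

Next we show that the geodesics meet, by a modification argument in the spirit of \cite{LN}. Their distance in any row is nonnegative with mean $L$. Suppose they use edges $x<y\le x+K$ in row $t<N$. Raise the edge after $x$ by $4K+1$, so that the best continuations from $x$ and $y$ both use it. Then raise $y$ by the amount, at most $4K$, that makes the best path through $y$ gain $4K+1$ in total. The best path through any other edge of row $t$ gains no more. So the new geodesics use $x$ and $y$ and first meet in row $t+1$. This map is injective, and its images for different $t$ are disjoint. By (A1), the geodesics are disjoint with probability at most $L/K+C_K/(N-1)$.

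A meeting in row $1$ requires a first horizontal run of length at least $L/2$. By (a) this has probability $o(1)$ as $L\to\infty$, uniformly in $N$. So $\PP(A_L)$ is close to $1$ when $L$ and then $N$ are large.

Let $s=\pm A'/\sqrt L$. By (a) and Cauchy--Schwarz, $\E[e^{sX_\ell};A_\ell]\ge m_\ell/2$ for $L/2\le\ell\le L$. Hence \eqref{eq:mgf} and \eqref{eq:lower} give $m_L\ge e^{cA'^2}$. Take $A'$ large and apply the Paley--Zygmund inequality to $e^{sX_L}$. \qed

\section{Fluctuations and wandering of geodesics}

In this section we find the natural space-time scales in terms of $\lambda$, about which we know only convexity so far. Comparing nearby values of $\theta$ is standard in solvable models \cite{BCS}. Our use of barriers with the Harris inequality follows \cite{BSS14,BSaS}.

\begin{notation}
Let $v$ be a subgradient of $\lambda$ at $\theta$, and let $\nu$ be the measure $\lambda''$. For small $\delta>0$ put
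\begin{gather*}
\phi(a)=\lambda(\theta+a)-\lambda(\theta)-va,\qquad \Delta(\theta,\delta)=\phi(\delta)+\phi(-\delta),\\
\sigma=\delta^{-1},\qquad r=\delta^{-2},\qquad \tau=\tau(\theta,\delta)=\sigma/\Delta(\theta,\delta)\in[cr,\infty].
\end{gather*}
For $\bp=(x,t)$ write $\bar\bp=\bar x=x-vt$. The \emph{centered weight} of a path is its $\theta$-weight minus $\lambda(\theta)$ times the number of its rows, and $\tT$ is the corresponding passage time. The \emph{displacement} from $\bp$ to $\bq$ is $d(\bp,\bq)=|\bar\bq-\bar\bp|$. When the levels are $0$ and $t$ we write $\tT(x,y)$ and $d(x,y)$.
\end{notation}

\subsection{Upper bounds}

\begin{proposition}\label{prop:up}
Let $\Sigma=\sigma+t\Delta(\theta,\delta)$.
\begin{enumerate}[(i)]
\item $\|F_t(\theta')-t\lambda(\theta')\|_p\le C\sqrt{\sigma\Sigma}$ for $|\theta'-\theta|\le\delta/2$.
\item $U=\max_{|x|\le r,\,y}[\tT(x,y)+\delta d(x,y)/2]$ satisfies $\|U\|_p\le C\Sigma$.
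\item Let $N\ge t$. Consider the paths from $\bo$ to level $N$ whose $\theta$-weight is within $20$ of the best. The maximum of $|\bar\bq|$ over their vertices $\bq$ on level $t$ has $L^p$ norm at most $C\sigma\Sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $E_k$ be the supremum of the norm in (i) over $|\theta'-\theta|\le(1-2^{-k})\delta$. This is a bounded sequence. Fix such a $\theta'$, and put $\eps=2^{-k-1}\delta$ and $f(y)=T^{\theta'}(\bo,(y,t))-t\lambda(\theta')$. Comparison with $F_t(\theta'\pm\eps)$ gives
\[
f(y)\le\max f+U'-\eps|\bar y|,\qquad U'\ge 0,\qquad\|U'\|_p\le C(E_{k+1}+\Sigma).
\]
Put $R=(E_{k+1}+\Sigma)/\eps+\eps^{-2}$. The maximizer of $f$ satisfies $\|\bar y\|_p\le CR$.

For small $\eta>0$ let $\ell=CR\eta^{-1/p}$ and $b=C\sqrt{\ell\log(1/\eta)}$. With probability at least $1-3\eta$, the $\theta'$-geodesics to level $t$ from $0$ and from $\ell$ have different endpoints, hence are disjoint, and their $\theta'$-weights differ by at most $b$. By the BK inequality, $S(a)=\PP(F_t(\theta')\ge a)$ satisfies
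\[
S(a)\le S(a-b)^2+3\eta\qquad\text{for all }a.
\]
So $S$ falls from $1-10\eta$ to $10\eta$ on an interval of length $Cb\log(1/\eta)$. Integrating over $\eta$ gives $\|F_t(\theta')-\E F_t(\theta')\|_p\le C\sqrt R$.

For the mean, let $B(y)=H^{\theta'}_N(y,t)-H_N^{\theta'}(vt,t)$. It is centered and independent of $f$, and
\begin{equation}\label{eq:add}
\E F_N(\theta')-\E F_{N-t}(\theta')-t\lambda(\theta')=\E\max_y[f(y)+B(y)].
\end{equation}
The right side is at least $\E\max f$. It exceeds $\E\max f$ by at most $\E\max_y[B(y)-(\eps|\bar y|-U')_+]\le C\sqrt R$, by \eqref{eq:B}. The Ces\`aro limit in $N$ of the left side is zero. Hence $|\E\max f|\le C\sqrt R$, and $E_k\le C\sqrt R$. With $e_k=E_k/\sqrt{\sigma\Sigma}$ this yields
\begin{equation}\label{eq:iter}
e_k\le C2^k(1+e_{k+1})^{1/2}\qquad(k\ge1).
\end{equation}
A bounded sequence that satisfies \eqref{eq:iter} has $e_1\le C'$, where $C'$ depends only on $C$. This proves (i). Part (ii) follows from (i) at $\theta\pm\delta/2$ and \eqref{eq:B}. For (iii), take $\theta'=\theta$. The vertices in question maximize $f+B$ up to $20$, so (i), (ii) and \eqref{eq:B} apply.
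\end{proof}

\begin{lemma}\label{lem:sand}
Let $x\le x'$, $a>0$, and let $\bq$ be on level $t\le N$. If the $(\theta+a)$-geodesic from $(x,0)$ to level $N$ visits level $t$ weakly to the right of $\bq$, then
\[
T^\theta((x',0),\bq)-T^\theta((x,0),\bq)\le H_N^{\theta+a}(x',0)-H_N^{\theta+a}(x,0)+a(x'-x).
\]
The reverse inequality holds with $-a$ in place of $a$ if the $(\theta-a)$-geodesic from $(x',0)$ visits level $t$ weakly to the left of $\bq$. Also, $H_N^{\theta+a}(x,0)+ax-H_N^\theta(x,0)$ is nondecreasing in $x$.
\end{lemma}

\begin{proof}
Two paths whose endpoints are in opposite order share a vertex. Exchanging their tails shows that $T((x',0),\bq)-T((x,0),\bq)$ does not decrease as $\bq$ moves right. All three claims follow.
\end{proof}

The model is invariant under $\bp\mapsto-\bp$, so there are similar bounds for moving the upper endpoint.

\subsection{Barriers and the doubling property}

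Let $t\le\tau$, and fix a constant $R_0\ge1$ with $\PP(U\le R_0\sigma/4)\ge1/2$. We say that $a$ \emph{steers with error} $\eta$ if, with probability at least $1-\eta$, the $(\theta+a)$-geodesic from $\bo$ to level $t$ ends at a point with $\operatorname{sign}(a)\,\bar y\ge(R_0+2)r$.

\begin{lemma}\label{lem:bar}
For every $A_0$ there are $\eta,c_0\in(0,1/4)$ with the following property. Suppose that $t\le\tau$, that some $|a_0|\le A_0\delta$ steers with error $1/4$, and that some $|a|\le A\delta$ steers with error $\eta$. Then $\E\tT(0,vt)\le-c_0\sigma$, and for every $\eps>0$
\begin{equation}\label{eq:bar}
\PP\Big(\tT(x,y)\le-c_0\big(\sigma+\delta d(x,y)\big)+\eps\delta|x|\ \text{ for all }x,y\Big)\ge c(A_0,A,\eps).
\end{equation}
\end{lemma}

\begin{proof}
Fix $y$ with $|\bar y|\le(R_0+1)r$, and say $a_0>0$. By Lemma~\ref{lem:sand} and \eqref{eq:B}, we have $\tT(0,y+r)\ge\tT(0,y)-C\sigma$ with probability at least $1/2$. Put
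\[
Y=H_N^\theta(\bo)-H^\theta_N(y,t)-t\lambda(\theta)=\max_{y'}\big[\tT(0,y')+H^\theta_N(y',t)-H^\theta_N(y,t)\big].
\]
Then $Y\ge\tT(0,y)$ and $\|Y\|_2\le C\sigma$. For large $N$, Proposition~\ref{prop:diff}(b) and independence give an event $E$ of probability at least $c$ on which $Y\ge\tT(0,y)+\sigma$. There are arbitrarily large $N$ with $\E Y\le1$. So $\tT(0,y)$ is bounded above by $Y-\sigma\mathbf 1_E$, which has mean at most $-c\sigma$ and $L^2$ norm at most $C\sigma$. This proves the first claim. It also shows that $\PP(\tT(0,y)\le-2c_1\sigma)\ge2c_1$, where $c_1=c_1(A_0)$.

Take $\eta=c_1/4$, and say $a>0$. Cover the pairs with $0\le x\le r$ and $d(x,y)\le R_0r$ by cells $[x',x'+\eps'r]\times[y'-\eps'r,y']$. Apply Lemma~\ref{lem:sand} at each endpoint. If $\eps'$ is small in terms of $A$ and $c_1$, then with probability at least $1-c_1$ we have $\tT\le\tT(x',y')+c_1\sigma$ on the cell. So $\tT\le-c_1\sigma$ on the cell with probability at least $c_1$.

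These events and $\{U\le R_0\sigma/4\}$ are decreasing. By the Harris inequality, with probability at least $c$ we have $\tT(x,y)\le-c_0(\sigma+\delta d(x,y))$ for $0\le x\le r$ and all $y$. The same holds for each block $kr\le x\le(k+1)r$. For large $|k|$, Proposition~\ref{prop:up}(ii) shows that the inequality in \eqref{eq:bar} holds on block $k$ with probability at least $1-C(\eps k)^{-2}$. Apply the Harris inequality once more.
\end{proof}

\begin{proposition}\label{prop:doub}
There are $0<\alpha\le\beta$ such that, for short intervals $I\subset I'$ with $|I'|=A|I|$,
\begin{equation}\label{eq:doub}
\nu(I)>0\qquad\text{and}\qquad cA^\alpha\le\nu(I')/\nu(I)\le CA^\beta .
\end{equation}
Hence $\lambda$ is $C^1$ and strictly convex, and $cA^{2+\alpha}\le\tau(\theta,\delta)/\tau(\theta,A\delta)\le CA^{2+\beta}$.
\end{proposition}

\begin{proof}
We show that $\Delta(\theta,3\delta)\le C\Delta(\theta,\delta)$. This says that $\nu$ is locally a doubling measure. It is not zero, so \eqref{eq:doub} follows.

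We may assume that $\phi(3\delta)\ge\phi(-3\delta)$ and $\phi(3\delta)>0$. Put $t=\lceil K\sigma/\phi(3\delta)\rceil$ for a large constant $K$. We must bound $\tau/t$, so we may assume that $t\le\tau$. Let $\eta$ correspond to $A_0=4$ in Lemma~\ref{lem:bar}.

Put $a_k=(4-2^{1-k})\delta$ and $e_k=t\phi(a_k)/\sigma$. If the $(\theta+a_k)$-geodesic ends at $\bar y<(R_0+2)r$, then
\[
t\phi(a_k)\le|F_t(\theta+a_k)-t\lambda(\theta+a_k)|+|F_t(\theta)-t\lambda(\theta)|+C\sigma .
\]
Apply Proposition~\ref{prop:up}(i) at $\theta+a_k$ with $2^{-k}\delta$ in place of $\delta$. If no $a_k$ steers with error $\eta$, we obtain \eqref{eq:iter}, and so $K\le e_1\le C'$. Therefore Lemma~\ref{lem:bar} applies when $K$ is large.

Let $n\le\tau$ be a multiple of $mt$, and split the first $n$ rows into blocks of $mt$ rows. With probability $c(m)$, the event in \eqref{eq:bar} with $\eps=c_0/(2m)$ occurs in all $m$ slabs of a given block. The centered passage time across the block, from $x$ to $y$, is then at most
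\[
-c_0m\sigma+c_0\delta|\bar x|-c_0\delta|\bar y|/2 .
\]
By Proposition~\ref{prop:up} and \eqref{eq:B}, the conditional mean of $F_n(\theta)$ given such a block is at most $\E F_n(\theta)+(C-c_0m)\sigma$. So for a large constant $m$, the conditional mean given one block has variance at least $c\sigma^2$. The blocks are independent, so these variances sum to at most $\Var F_n(\theta)\le C\sigma^2$; compare \cite{WA}. Thus the number of blocks is bounded.
\end{proof}

\subsection{Uniform estimates}

From now on $v=\lambda'(\theta)$, and $K$ below is any fixed constant.

\begin{lemma}\label{lem:steer}
There is $\gamma>0$ with the following property. Let $t\le K\tau$, $1\le Z\le\delta^{-\gamma}$ and $|\lambda'(\theta')-v|\le KZr/\tau$. Then $|\theta'-\theta|\le CZ^{1/\alpha}\delta$. On level $t$, the $\theta'$-geodesic from $\bo$ to any level $N\ge t$ deviates from $\lambda'(\theta')t$ by at most $CZ^{1-\gamma}r$ in $L^p$.
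\end{lemma}

\begin{proof}
Let $I=[\theta-\delta,\theta+\delta]$, so that $\nu(I)\asymp r/\tau$. By \eqref{eq:doub} there is a concentric interval $I'$ that contains $\theta'\pm\delta$ and has $\nu(I')\asymp Z\nu(I)$. The ratio $A=|I'|/|I|$ lies between $cZ^{1/\beta}$ and $CZ^{1/\alpha}$. So $\nu[\theta'-\delta,\theta'+\delta]\le CZ^{1-\alpha/\beta}\nu(I)$. Apply Proposition~\ref{prop:up}(iii) at $\theta'$.
\end{proof}

\begin{lemma}\label{lem:ker}
If $\tau/K\le t\le K\tau$, then $\big\|\max_{|x|,|\bar y|\le Kr}|\tT(x,y)|\big\|_p\le C\sigma$.
\end{lemma}

\begin{proof}
For $K\le Z\le\delta^{-\gamma}$ choose $\theta^\pm$ with $\lambda'(\theta^\pm)=v\pm4Zr/t$. The following hold with probability at least $1-CZ^{-p}$. The $\theta$-geodesic from $\bo$ to level $t$ ends at $|\bar y|\le Zr$, with centered weight at most $Z\sigma$ in absolute value. By Lemma~\ref{lem:steer}, Lemma~\ref{lem:sand} applies with $\theta^\pm$ at both endpoints, for all $|x|,|\bar y|\le Zr$. The increments of $H$ that appear there are at most $Z\sigma$. Moving one endpoint at a time, we get $|\tT|\le CZ^{1+1/\alpha}\sigma$. If this fails for $Z=\delta^{-\gamma}$, use the Lipschitz bound and Proposition~\ref{prop:up}.
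\end{proof}

\begin{proposition}\label{prop:reg}
There is $Y$ with $\|Y\|_p\le C$ such that, for all $\bp,\bq$ in levels $[0,K\tau]$ with $\bq$ not below $\bp$,
\begin{equation}\label{eq:reg}
\begin{aligned}
\tT(\bp,\bq)&\le Y\sigma(1+|\bar\bp|/r)^{1/4}-\delta d(\bp,\bq)/4,\\
\tT(\bp,\bq)&\ge-Y\sigma(1+|\bar\bp|/r)^{1/4}\qquad\text{if }d(\bp,\bq)\le1 .
\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
For $2^k\le\tau$ define $\delta_k\ge\delta$ by $\tau(\theta,\delta_k)=2^k$; for bounded $k$ take a fixed small value. Cut each dyadic slab of $2^k$ rows into cells of width $\delta_k^{-2}$. To each cell attach the sum of the absolute values of the variables in Proposition~\ref{prop:up}(ii) and Lemma~\ref{lem:ker}. Divide it by $(1+|\bar x|/r)^{1/4}$, where $x$ is the position of the cell, and let $Y_k$ be the supremum over the cells.

By Proposition~\ref{prop:doub}, $1/\delta_k\le C\sigma(2^k/\tau)^{c}$, and the number of cells in an $r\times\tau$ box is polynomial in $\tau/2^k$. Using high moments, we get $\|\sum_kY_k\|_p\le C\sigma$. Any interval of rows is a union of dyadic slabs, with boundedly many of each size. Following the line $\bar x=\bar\bp$ through them gives the lower bound. For the upper bound, let $s\ge d(\bp,\bq)$ be the sum of the displacements of a path across these slabs. Its centered weight is at most $C\sum_kY_k\,(1+(|\bar\bp|+s)/r)^{1/4}-\delta s/2$. Half of the last term absorbs the dependence on $s$ in the first.
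\end{proof}

\begin{corollary}\label{cor:bar}
For every $A$, the following has probability at least $c(A,K)$. Whenever $|\bar\bp|\le Kr$, and $\bp,\bq$ are in levels $[0,K\tau]$ with $\bq$ above $\bp$ by $t\ge0$ levels,
\[
\tT(\bp,\bq)\le\sigma-A\sigma\big(t/\tau+d(\bp,\bq)/r\big).
\]
\end{corollary}

\begin{proof}
Let $\delta'=A'\delta$ with $A'$ large, and cut the rows into slabs of length between $\tau(\theta,\delta')/2$ and $\tau(\theta,\delta')$. By Lemma~\ref{lem:steer}, Lemma~\ref{lem:bar} applies to each slab at scale $\delta'$, with $c_0$ independent of $A'$. By the Harris inequality, with probability $c(A',\eps)$ every slab satisfies the event in \eqref{eq:bar} and the upper bound in \eqref{eq:reg} with $Y=A'^{1/4}$, both at scale $\delta'$. A path crosses at least $cA'^2t/\tau-2$ full slabs and loses $c_0\sigma/A'$ in each. It also loses $c_0A'\delta$ per unit of displacement. Summing over the slabs gives the claim if $A'$ is large and then $\eps$ is small.
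\end{proof}

\begin{lemma}\label{lem:tie}
Let $\tau/K\le t\le K\tau$. Consider any family of paths from $\{|x|\le Kr\}$ on level $0$ to level $t$. Score a path from $x$ to $y$ by its centered weight plus $h(x)+b(y)$, where $h\le K\sigma$ and $b(y)\le K\sigma+\delta|\bar y|$ are deterministic. Let $V_1$ be the best score, and let $V_2$ be the best score of a path disjoint from the best path. Then for $\eps\le\sigma$,
\[
\PP(V_1\ge-K\sigma,\ V_2>V_1-\eps)\le C\eps/\sigma .
\]
\end{lemma}

\begin{proof}
Condition on the best path and its weights, with $V_1\ge-K\sigma$. Let $P(a)$ be the conditional probability that $V_2\le V_1-a$. By Remark~\ref{rem:tools}, $P$ is log-concave, and $P(0)=1$. By the Harris inequality and Corollary~\ref{cor:bar}, $P(\sigma)\ge c$. Hence $P(\eps)\ge c^{\eps/\sigma}$.
\end{proof}

\section{Loss of memory at a contact}

In this section we show that the two sums in Lemma~\ref{lem:insert} are asymptotically proportional. This is a ratio limit theorem, like those for arm events in percolation \cite{Kes,GPS}. As there, the proof decouples the inside of a box from the outside.

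Fix $K_0$ such that $\tau(\theta,L^{-2})\le L^{K_0}/2$ for large $L$. Call a system \emph{$L$-admissible} if its sources lie in $[-L^{5/4},L^{5/4}]$, the two colors are at least $L$ apart, the initial values are at most $L^{2/3}$ in absolute value, and $N\ge L^{K_0}$.

\begin{proposition}\label{prop:mix}
There are numbers $\kappa_L(\theta)\in[0,C]$ such that, as $L\to\infty$, uniformly in $\theta$ and in $L$-admissible systems,
\[
\int_{|u|\le L^{3/4}}\Big|\Phi^+(u)-\Phi(u)-\frac{\kappa_L(\theta)}2\big(\Phi(u+1)+\Phi(u-1)-2\Phi(u)\big)\Big|\,du\to0 .
\]
\end{proposition}

We set up the notation and state two lemmas. Then we deduce the proposition, and prove the lemmas in separate subsections.

The \emph{contact measure} of a system is $\mathbf 1_{\cE_t}\,du\,d\PP$ on triples $(u,\omega,t)$ with $|u|\le L^{3/4}$. Its mass is at most $C$ by \eqref{eq:count}. The second difference of $\Phi$ is $\E(1-|X-u|)_+$, so by Lemma~\ref{lem:insert} and \eqref{eq:B} the integral of $k'_t$ tends to $1$. In particular the mass is at least $c$. Take two $L$-admissible systems with the same $\theta$. Let $\mu$ be the equal mixture of their normalized contact measures, with a label that records the system.

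Let $\Lambda$ be a large power of $2$ and let $\eps_0$ be small. Put $J=\lfloor\eps_0\log_\Lambda L\rfloor$ and $\delta_j=L^{-\eps_0}\Lambda^{-j}$ for $0\le j\le J+1$. Write $\sigma_j,r_j,\tau_j$ for the corresponding scales, with $\tau_j$ rounded down to a power of $2$. We choose $\eps_0$ so that $\tau_{J+1}\le L^{1/4}$.

A \emph{$j$-cell} is the intersection of a dyadic slab of $\tau_j$ rows with a column $\{\bar x\in\zeta+[iSr_j,(i+1)Sr_j)\}$, $i\in\ZZ$. Here $S$ is a large constant, and $\zeta$ is uniform on $[0,Sr_J)$ and independent of everything else under $\mu$. The cell of a contact is given by its time $t$ and the column of its location. If this cell has rows $(a_j+\tau_j,a_j+2\tau_j]$, the \emph{$j$-box} is the part of the same column in rows $(a_j,b_j]$, where $b_j=a_j+3\tau_j$. Let $\cG_j$ be generated by the label, $u$, $\zeta$, the $j$-cell, and the weights outside the $j$-box. The boxes are nested, so $\cG_j$ decreases in $j$. Given $\cG_j$, the measure $\mu$ is proportional to $\PP$ on the weights in the box, times counting measure on $t$, restricted to contacts in the cell.

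At scale $j$ we use \emph{local coordinates}. The origin is the lower end of the last red edge of row $a_j+1$, which is $\cG_j$-measurable. Let $h(\bp)$ be the best value of a path from the sources to $\bp$, and let $H=H_N^\theta$. We use centered weights, and add constants so that $h$ vanishes at the origin and $H$ vanishes at the point $\bar x=0$ of level $3\tau_j$. The same constants normalize the values of paths, and hence $V$. The two \emph{contact paths} are the best paths through the location with a red and with a blue edge in row $t$.

\begin{definition}
Scale $j$ is \emph{$(M_0,R,M)$-regular} if $0\le a_j<b_j\le N$ and, in local coordinates and on levels $[0,3\tau_j]$:
\begin{enumerate}
\item[(R1)] both contact paths stay in $|\bar x|\le M_0r_j$;
\item[(R2)] $|V|$, $|h(\bp)|$, $|H(\bp)|$ and $\tT(\bp,\bq)$ are at most $M\sigma_j$ whenever $|\bar\bp|,|\bar\bq|\le Rr_j$.
\end{enumerate}
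\end{definition}

\begin{lemma}\label{lem:scales}
For every $\eta>0$ there is $M_0$, and then for every $R$ there is $M$, such that for large $L$
\[
\frac1J\sum_{j=1}^J\mu\big(\text{scale $j$ is not $(M_0,R,M)$-regular}\big)\le\eta .
\]
\end{lemma}

Let $k$ be a translation invariant function of the local data with $|k|\le1$, and put $K_j=\E_\mu[k\mid\cG_j]$. For $j'<j$, let $o$ be the position of the local origin of scale $j$ relative to the $j'$-columns, modulo their width. It is $\cG_j$-measurable. It is uniform and independent of the label and $u$.

\begin{lemma}\label{lem:regen}
For every $M_0$ there is $R\ge M_0$, and then for every $M$ there is $c_*>0$, with the following property. Call scale $j$ \emph{good} if it is $(M_0,R+1,M)$-regular and its column contains $\{|\bar x|\le(R+1)r_j\}$. There are a measure $\mu_j\le\mu$ and a random element $\mathsf C$, defined $\mu_j$-almost everywhere, such that:
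\begin{enumerate}[(i)]
\item Given $\cG_j$, the mass of $\mu_j$ is at least $c_*\mu(j\text{ is good}\mid\cG_j)$, and the normalized law of $\mathsf C$ is deterministic.
\item Let $M_0',M'$ be given, and let $j'=j-m$ with $m$ large in terms of $M_0',M',S$. There is a function $|\widehat K|\le1$ with
\[
\int|K_{j'}-\widehat K(\mathsf C,o)|\,d\mu_j\le4\mu\big(\text{scale $j'$ is not $(M_0',M_0'+S,M')$-regular}\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:mix}]
Fix $\eta$. Choose $M_0,R,M,c_*$ from the two lemmas, and put $S=R/\eta$ and $\eps=(c_*\eta)^2$. Choose $M_0',M'$ from Lemma~\ref{lem:scales} with $\eps$ in place of $\eta$, and then choose $m$. Martingale increments are orthogonal, so $\sum_j\E_\mu(K_j-K_{j-m})^2\le m$. Hence for large $L$ there is $j$ with three properties: scale $j$ is irregular with probability at most $4\eta$; scale $j'=j-m$ is irregular with probability at most $4\eps$; and $\E_\mu(K_j-K_{j'})^2\le\eps$. Because $\zeta$ is uniform, scale $j$ is good with probability at least $1-C\eta$.

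Let $\bar K(o)$ be the average of $\widehat K(\mathsf C,o)$ over the deterministic law of $\mathsf C$. By Lemma~\ref{lem:regen},
\[
c_*\E_\mu\big[|K_j-\bar K(o)|;\ j\text{ is good}\big]\le\int|K_j-\widehat K(\mathsf C,o)|\,d\mu_j\le\sqrt\eps+16\eps .
\]
So $\E_\mu|K_j-\bar K(o)|\le C\eta$. Since $o$ is independent of the label and $u$, the conditional mean of $k$ given these two is within $C\eta$ of a constant in $L^1(\mu)$.

Now fix the first system for each $L$ and $\theta$, and let $\bar k_L$ be its mean of $k$. As $\eta$ is arbitrary, uniformly over the second system,
\[
\int_{|u|\le L^{3/4}}\Big|\sum_t\E[k;\cE_t]-\bar k_L\sum_t\PP(\cE_t)\Big|\,du\to0 .
\]
Apply this to the two functions of Lemma~\ref{lem:insert}; times $t\ge N-1$ have no regular scale and are negligible. We have $\bar k'_L\ge c$, so $\kappa_L=2\bar k_L/\bar k'_L$ works.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:scales}}

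A contact is a special point, and the weights near it need not be typical. We therefore show that most scales are regular around \emph{every} possible contact.

\emph{Reduction.} Apply Lemma~\ref{lem:tie} with $\delta=L^{-2}$ and $\eps=CL^{5/4}$, conditionally on the rows above $\tau(\theta,\delta)$. By \eqref{eq:B} and Proposition~\ref{prop:up}, its bounds on $b$ and $V_1$ hold with probability close to $1$ when $K$ is large. So the best red and blue paths meet before row $L^{K_0}/2$ with probability $1-o(1)$. By \eqref{eq:count} we may discard the times $t\ge L^{K_0}/2$. After that, we may discard any event of $\PP$-probability $L^{-C}$ with $C$ large.

Fix a small $\eps>0$. By Proposition~\ref{prop:up}(iii) and a union bound, we may assume the following for every $j$: in the rows that concern us, a path of deficit at most $20$ is displaced by at most $L^\eps r_j$ over any $3\tau_j$ or fewer rows. Then $t>2\tau_{J+1}$, since the two colors start $L$ apart, and only polynomially many times and locations are possible. Fix one of these as a deterministic point, and measure $\bar x$ from it. The levels $a_j,b_j$ are now deterministic, and their distances from $t$ lie in $[\tau_j,2\tau_j]$.

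\emph{Local variables.} For $1\le j\le J$, let $Y_j\ge1$ be the least power of $2$ with these two properties.
\begin{enumerate}[(a)]
\item The bounds \eqref{eq:reg} hold at scale $\delta_j$, with $Y=Y_j$, in each of the slabs $(a_{j+1},a_j]$ and $(b_j,b_{j+1}]$.
\item For every power of two $Z\in[Y_j,2L^\eps]$ and each sign, the geodesic from $\bar x=\pm Zr_{j-1}$ on level $b_{j-1}$ to $\bar x=\pm Zr_{j+1}$ on level $b_{j+1}$ has $\pm\bar x\le Zr_j/4$ on level $b_j$. The same holds for the levels $a_{j-1},a_{j+1},a_j$.
\end{enumerate}
We claim that $\|Y_j\|_p\le C$. For (a) this is Proposition~\ref{prop:reg}. For (b), compare with the $\theta'$-geodesic from the same point, where $\lambda'(\theta')=v\pm4Zr_{j+1}/\tau_{j+1}$. We have $r_{j+1}\tau_j/\tau_{j+1}\le C\Lambda^{-\alpha}r_j$. So for large $\Lambda$, its line of drift has $\pm\bar x\le Zr_j/8$ on level $b_j$ and $\pm\bar x\ge2Zr_{j+1}$ on level $b_{j+1}$. By Lemma~\ref{lem:steer} and the ordering of geodesics, (b) fails for a given $Z$ with probability at most $CZ^{-p}$.

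The $Y_j$ with $j$ of a given parity are independent. For any $p$ we can choose $M_1$ with $\E\max(1,2Y_j/M_1)^{2p}\le2$. Then
\[
\PP\Big(\sum_j\log_+(2Y_j/M_1)\ge\eta J\Big)\le2^Je^{-p\eta J}.
\]
Since $J\asymp\log L$, a large $p$ allows a union bound over the point. We may also assume that all $Y_j\le L^\eps$, and that \eqref{eq:reg} holds in $(a_1,b_1]$ at scale $\delta_0$ with $Y=L^\eps$. Put $Y_0=Y_{J+1}=L^\eps$ and $Y_j^*=\max_i2^{-|i-j|}Y_i$. For small $\eps$, all but $C\eta J$ scales then satisfy $Y_j^*\le M_1$.

\emph{Wandering.} Let $Z_j$ be the largest value of $|\bar x|/r_j$ on the contact paths at levels $a_j$ and $b_j$. These paths are geodesics on each side of the contact. So (b) and the ordering of geodesics give
\[
Z_j\le\tfrac12\max(Z_{j-1},Z_{j+1},Y_j),
\]
a recursion of the kind used in \cite{New,Gan}. Iterating it gives $Z_j\le Y^*_j$.

\emph{Passage times.} Suppose that $Y_j^*\le M_1$. Sum (a) over the slabs of index $i\le j$, as in the proof of Proposition~\ref{prop:reg}. The sum converges geometrically, because
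\[
Y_i\sigma_i(r_j/r_i)^{1/4}\le M_1\sigma_j(2\Lambda^{-1/2})^{j-i}.
\]
So \eqref{eq:reg} holds on all levels $[a_{j+1},b_{j+1}]$ at scale $\delta_j$, with a constant $Y$ and with $\delta_j/8$ in place of $\delta/4$.

Given $R'$, Lemma~\ref{lem:ker} and the same large deviation bound give a constant $M_2$ such that the following holds at all but $\eta J$ scales. The centered passage times across the two slabs in (a) are at least $-M_2\sigma_j$, for inner endpoints with $|\bar x|\le R'r_j$ and outer endpoints with $|\bar x|\le M_1r_{j+1}$.

At such a scale, normalize $h$ and $H$ to vanish where a contact path visits levels $a_{j+1}$ and $b_{j+1}$, respectively. The upper bound in \eqref{eq:reg} gives $V\le C\sigma_j$. The lower bounds give $h,H\ge-C\sigma_j$ on $\{|\bar x|\le R'r_j\}$ in levels $[a_j,b_j]$. Since $h+H\le V$, all three are $O(\sigma_j)$ there.

First take $R'=M_1$. Each contact path then has centered weight at least $-C\sigma_j$ between levels $a_j$ and $b_j$. By \eqref{eq:reg} it stays in $|\bar x|\le Cr_j$. The local origin lies between the two contact paths, so (R1) holds with some $M_0$. Now take $R'=R+M_0$ to get (R2). Finally, replace $\eta$ by $\eta/C$. \qed

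\subsection{Proof of Lemma~\ref{lem:regen}}

Use local coordinates $(\bar x,t)$, drop the index $j$, and put $\ell=\tau/16$. In rows $(0,3\tau]$, let $\cC=\{|\bar x|\le Rr\}$ and $Q=\{|\bar x|\le(R+1)r\}$. Condition on $\cG_j$ and also on all weights outside $Q$. We work with the unnormalized contact measure on the weights in $Q$. We may assume that the good event has positive mass. Then $Q$ lies in the box, and the bounds on $h$ and $H$ in (R2) hold on levels $0$ and $3\tau$, respectively.

Let $\cO$ be the event that every path avoiding $\cC$, from a source or a vertex of $Q$ to level $N$ or a vertex of $Q$, has normalized value at most $M\sigma$. It is decreasing, depends only on $Q\setminus\cC$, and follows from (R2). We show that the good event has mass at most $C\PP(\cO)/\sigma$, and then construct $\mu_j$ with mass $c\PP(\cO)/\sigma$.

\subsubsection{The mass of the good event}
On the good event the contact paths lie in $\cC$. So there is also a contact in the system whose paths are confined to $\cC$, with initial values $h(\cdot,0)$ and terminal values $H(\cdot,3\tau)$. In that system the best value is at least $-(M+1)\sigma$, and the best value from any vertex of $\cC$ on level $\tau$ is at most $M\sigma$. These conditions concern only the weights in $\cC$, so they are independent of $\cO$. Apply Lemma~\ref{lem:contact} with $t_0=\tau$. Then apply Lemma~\ref{lem:tie} to rows $(0,\tau]$, conditionally on the later rows. The mass is at most $C\PP(\cO)/\sigma$.

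\subsubsection{Three channels}
Let $D$ be a large constant, and let $R\ge M_0$ be much larger. Among paths in $\cC$, let $\Gamma^\pm$ be the geodesic from $(\pm Dr,\tau)$ to $(\pm Dr,\tau+3\ell)$, and let $\Gamma^0$ be the geodesic from $(0,\tau+4\ell)$ to $(0,3\tau)$. Let $\mathcal B$ be the union of the following sets of edges:
\begin{itemize}
\item the side walls $Q\setminus\cC$;
\item the middle wall $\{|\bar x|\le r\}$ in rows $(0,\tau+3\ell]$;
\item the edges of $Q$ in rows $(\tau,\tau+3\ell]\cup(\tau+4\ell,3\tau]$ that are not on $\Gamma^\pm$ or $\Gamma^0$.
\end{itemize}
Call a path with endpoints in $Q$ \emph{barred} if it lies in $\mathcal B$ and has at least $\ell$ rows or displacement at least $r/2$. For a constant $A$ to be chosen, let $\Omega$ be the event that:
\begin{enumerate}[(a)]
\item every path in $Q$ from $\bp$ to $\bq$ within rows $(\tau,3\tau]$ has centered weight at most $\sqrt R\sigma-\delta d(\bp,\bq)/4$;
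\item each of $\Gamma^\pm,\Gamma^0$ stays within displacement $(D-2)r$ of its start, and these three geodesics, as well as the two geodesics in $\cC$ from the ends of $\Gamma^\pm$ to the start of $\Gamma^0$, have centered weight at least $-\sqrt R\sigma$;
\item every barred path has centered weight at most $-A\sigma$.
\end{enumerate}
By Lemma~\ref{lem:ker} and Proposition~\ref{prop:reg}, (a) and (b) hold with probability at least $1/2$. Fix the five geodesics and their weights. They avoid $\mathcal B$, and (a), (c) and their optimality are decreasing in the other weights. So the Harris inequality and Corollary~\ref{cor:bar} give $\PP(\Omega)\ge2c_2$, where $c_2=c_2(A,R)>0$.

Split the weights in $Q$ into four groups. Let $\omega^0$ be those of $\cC$ above level $\tau$. Let $\omega^\pm$ be those of the two \emph{chambers} $\{r<\pm\bar x\le Rr\}$ in rows $(0,\tau]$. Let $\omega^*$ be the rest. The event $\Omega$ does not depend on $\omega^\pm$, and it is decreasing in $\omega^*$. The set $\Xi=\{\omega^0:\PP(\Omega\mid\omega^0)\ge c_2\}$ has probability at least $c_2$, and
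\begin{equation}\label{eq:outer}
\PP(\Omega\cap\cO\mid\omega^0)\ge c_2\PP(\cO)\qquad\text{for }\omega^0\in\Xi .
\end{equation}

Let $\bq^\pm$ be the first vertex of $\Gamma^\pm$ on level $\tau+\ell$, and let $\bq^0$ be the first vertex of $\Gamma^0$ on level $\tau+8\ell$. The \emph{reference system} has a red source $\bq^-$ with value $0$, a blue source $\bq^+$ with value $y$, and target $\bq^0$. Its paths lie in $\cC$ and have centered weights. It depends only on $(\omega^0,y)$. By (a) and (b), both of its source-to-target passage times lie in $[-5\sqrt R\sigma,\sqrt R\sigma]$. So its colors tie at a value $y=y_0(\omega^0)$ with $|y_0|\le6\sqrt R\sigma$.

\subsubsection{Tuning the two chambers}
Let $V^\pm$ be the best value of a path from the sources to $\bq^\pm$ that lies in $Q\cap\{\pm\bar x\ge r/4\}$ above level $0$. Given $\omega^0$ and $\omega^*$, it is a convex function of the Gaussians underlying $\omega^\pm$. Let $Y^\pm\sigma$ be the largest centered weight of a path in $Q\cap\{\pm\bar x\ge-r\}$ within rows $(0,\tau]$. Let $T^\pm$ be the centered passage time within the chamber from $(\pm Dr,0)$ to $(\pm Dr,\tau)$. On $\Omega$,
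\begin{equation}\label{eq:V}
T^\pm-(M+2\sqrt R)\sigma\le V^\pm\le(Y^\pm+M+\sqrt R)\sigma .
\end{equation}
The median of $T^\pm$ is at least $-C\sigma$, and $\PP(T^\pm\le-(C+1)\sigma)\ge c$ by Corollary~\ref{cor:bar}. So its convex quantile function, in the sense of Remark~\ref{rem:tools}(iv), is at least $(cg-C)\sigma$ for $g\ge0$.

Fix $\omega^0\in\Xi$ and condition on $\Omega\cap\cO$. This makes $\omega^*$ stochastically smaller. So $\E Y^\pm\le C_R$ still holds, with $C_R$ independent of $A$. With probability at least $1/2$, therefore, $\omega^*$ satisfies $\E[Y^\pm\mid\omega^*]\le4C_R$ for both signs. Fix such an $\omega^*$, and let $\mathsf q$ be the convex quantile function of $V^\pm$.

By \eqref{eq:V} there is a constant $M_3\ge M+R$ with $\mathsf q(0)\le M_3\sigma$. There is then a constant $g_1$ with $\mathsf q(g_1)\ge(M_3+4R)\sigma$, and $\mathsf q(g_1+1)\le C\sigma$. Put $I=[M_3\sigma,(M_3+4R)\sigma]$. By convexity $\mathsf q'\le C\sigma$ wherever $\mathsf q\in I$. Hence $V^\pm$ has density at least $c_3/\sigma$ on $I$.

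Choose a constant $M_4$ with $\PP(Y^\pm>M_4\mid\omega^*)\le c_3R/2$. On the event $\{Y^\pm\le M_4\}$, the density of $V^\pm$ is still at least $c_3/(2\sigma)$ on $I$, outside a set of length $R\sigma$. The two chambers are independent. So on the event
\begin{equation}\label{eq:tune}
V^\pm\ge M_3\sigma,\qquad Y^\pm\le M_4,
\end{equation}
the difference $y=V^+-V^-$ has density at least $c/\sigma$ on the whole interval $[-R\sigma,R\sigma]$. None of these constants depends on $A$. Put $M_5=2M+M_4+3\sqrt R$ and $A=2M_5+1$.

\subsubsection{Nearly optimal paths follow the channels}\label{sss:follow}
Assume $\Omega$, $\cO$, \eqref{eq:tune} and $|y-y_0|\le1$. Then
\begin{equation}\label{eq:level}
V\ge V^-+H(\bq^0)-6\sqrt R\sigma .
\end{equation}
The right side exceeds $(M+1)\sigma$, because $H(\bq^0)\ge-2\sqrt R\sigma$. We claim that the local data at all times in $[\tau+2\ell,\tau+7\ell-2]$ are those of the reference system.

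A path without barred subpaths cannot cross a wall. So it either avoids $\cC$, or lies in $Q$ during rows $(0,3\tau]$ and uses only one chamber. In both cases it contributes at most $M_5\sigma$. Any path from a source to level $N$ splits into $i\ge0$ barred subpaths and $i+1$ such pieces. If $i\ge1$, its value is at most $(i+1)M_5\sigma-iA\sigma<0$. So a path of deficit at most $C_0$ has no barred subpath, and by $\cO$ it lies in $Q$.

Such a path cannot stay in the middle wall for $\ell$ rows or move by $r/2$ inside it. So up to level $\tau+2\ell$ it stays on one side, $\pm\bar x\ge r/4$. It meets $\Gamma^\pm$ in both $(\tau,\tau+\ell]$ and $(\tau+\ell,\tau+2\ell]$. It also meets $\Gamma^0$ in both $(\tau+7\ell,\tau+8\ell]$ and $(\tau+8\ell,\tau+9\ell]$.

Now take the best path through a triple in the local data. It is a geodesic before and after the triple. Between two meetings with one of the $\Gamma$'s, its centered weight is at least that of $\Gamma$, hence at least $-3\sqrt R\sigma$. By (a) it stays in $\cC$ there, so it coincides with $\Gamma$. Thus it passes through $\bq^\pm$, with value $V^\pm$, and through $\bq^0$. It is red on the left side and blue on the right side, by the choice of the origin. By \eqref{eq:level}, its centered weight from $\bq^\pm$ to $\bq^0$ is at least $-13\sqrt R\sigma$. By (a) and the choice of $R$, this part stays in $|\bar x|\le Rr/3$. So it is a reference path. Conversely, every reference path extends to a full path, and its value increases by $V^-+H(\bq^0)$. This proves the claim.

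There is a contact at some time in $[\tau+3\ell,\tau+5\ell]$. To see this, extend the two reference geodesics to full paths. They have deficit at most $1$, so they have no barred subpath. Both have joined $\Gamma^0$ by row $\tau+5\ell$. Their edges in row $\tau+3\ell$ have different colors, because the best paths through these edges cannot cross the middle wall. So one of the two changes color between these rows, which is a contact.

Let $t$ be the first such time and put $\mathsf C=(\omega^0,y)$. By \eqref{eq:outer} and the density bound, we have found a part of the contact measure under which the law of $\mathsf C$ is at least
\[
c\,\PP(\cO)\sigma^{-1}\,\mathbf 1_\Xi(\omega^0)\,\mathbf 1\{|y-y_0(\omega^0)|\le1\}\,\PP(d\omega^0)\,dy .
\]
Multiply by a function of $\mathsf C$ to get equality. Integrating over the conditioned data defines $\mu_j$ and proves (i).

\subsubsection{Resampling a much smaller box}
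Let $Q'$ be the $j'$-box of the contact just constructed. It is determined by $\mathsf C$ and $o$. For large $m$ it has width at most $r$, and lies in $\{|\bar x|\le Rr/2\}$ and in rows $(\tau+2\ell,\tau+7\ell-2]$. Replace the weights in $Q'$, keeping $\bq^\pm$, $\bq^0$ and $y$. Call the new weights \emph{tame} if every path in $\cC$ between two vertices of $Q'$ has centered weight at most $\sigma$.

For tame weights, (a) holds with $3\sqrt R$ in place of $\sqrt R$. Indeed, by the original (a), an excursion from $Q'$ that leaves $\cC$ within $Q$ has centered weight at most $-\sigma$. So the part of a path in $Q$ between its first and last edges in $Q'$ has centered weight at most $\sigma$, and the original (a) covers the other two parts. The proof of the claim in \S\ref{sss:follow} needs only this weaker bound, and it uses (c) and the $\Gamma$'s only outside $Q'$. So the claim remains true for tame weights whenever \eqref{eq:level} holds. For tame weights, \eqref{eq:level} is therefore equivalent to the best reference value being at least $-6\sqrt R\sigma$.

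Let $\mathcal A$ be the set of tame weights with this last property. It depends only on $(\mathsf C,o)$. On $\mathcal A$, the contacts in the $j'$-cell and their local data are those of the reference system. So the mean of $k$ under $\mu(\,\cdot\mid\cG_{j'})$, conditioned on $\mathcal A$, is a function $\widehat K(\mathsf C,o)$; set it to zero if $\mathcal A$ has no mass. Then
\[
|K_{j'}-\widehat K(\mathsf C,o)|\le2\mu(\mathcal A^c\mid\cG_{j'}).
\]

Suppose that the original configuration and a resample from $\mu(\,\cdot\mid\cG_{j'})$ are both $(M_0',M_0'+S,M')$-regular at scale $j'$. Take $m$ so large that $2M'\sigma_{j'}\le\sigma$. By (R2) the new weights are tame, and $V$ changes by at most $\sigma$. Originally \eqref{eq:level} held with $5\sqrt R$ in place of $6\sqrt R$, so the resample is in $\mathcal A$. Since $\mu_j\le\mu$ and resampling preserves $\mu$, part (ii) follows. \qed

\section{The Brownian limit and the exponents}

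\subsection{Increments of passage times to a line}

\begin{proposition}\label{prop:BM}
Let $\kappa(L)=\kappa_{L^{9/10}}(\theta)$. As $L\to\infty$, uniformly in $\theta$ and $N\ge L^{K_0}$, the law of
\[
x\longmapsto L^{-1/2}\big(H_N^\theta(xL,0)-H_N^\theta(0,0)\big)
\]
approaches that of a two-sided Brownian motion with variance parameter $\kappa(L)$. The function $\kappa$ is slowly varying and lies in $[c,C]$ for large $L$. Changing $\theta$ by at most $L^{-1/2}$ changes $\kappa(L)$ by $o(1)$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:diff}(a), these processes are tight and have bounded moments. Take a subsequence along which they converge to $W$ and $\kappa(L)\to\kappa$. For $0=x_0\le\dots\le x_m$ and $u_0=0$, consider
\[
\varphi=\E\max_i\big(W(x_i)+u_i\big)
\]
as a function of $l_i=x_i-x_{i-1}$ and $w_i=u_i-u_{i-1}$. Color the first $i$ sources red and the others blue. After rescaling, Proposition~\ref{prop:mix} gives
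\[
\partial_{l_i}\varphi=\tfrac\kappa2\,\partial_{w_i}^2\varphi\qquad(l_i>0)
\]
in the sense of distributions. The function $\varphi$ is continuous up to $l_i=0$ and Lipschitz in $w$. By uniqueness for the heat equation, applied for each $i$ in turn, $\varphi$ is the same as for Brownian motion with variance parameter $\kappa$. The right derivative of $\varphi$ in $w_1$ is $1-\PP(W(x_i)<-u_i\text{ for }1\le i\le m)$. So $\varphi$ determines the finite-dimensional laws. Stationarity of the increments extends this to the whole line.

The same proof works, with the same constant, at any scale $L'\in[L^{19/20},L^{11/10}]$. Thus $\Var X_{L'}/L'=\kappa(L)+o(1)$ for all large $N$. This gives slow variation, and Proposition~\ref{prop:diff}(b) gives $\kappa\ge c$. Finally take $L'=L^{19/20}$. By the last claim of Lemma~\ref{lem:sand}, changing $\theta$ by at most $L^{-1/2}$ changes $X_{L'}$ by at most $2L'L^{-1/2}=o(\sqrt{L'})$ in $L^1$. By the moment bounds, the change is also $o(\sqrt{L'})$ in $L^2$.
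\end{proof}

\subsection{Curvature}

\begin{proposition}\label{prop:curv}
For every $A>0$, $\Delta(\theta,A\delta)/\Delta(\theta,\delta)\to A^2$ as $\delta\downarrow0$.
\end{proposition}

\begin{proof}
Let $t=\lfloor\tau\rfloor$ and $f(y)=\tT(0,vt+ry)/\sigma$. Let $W$ be an independent two-sided Brownian motion with variance parameter $\kappa(r)$. For $|a|\le1/4$ put
\[
P(a)=\E\sup_y\big[f(y)+ay+W(y)\big].
\]
By Proposition~\ref{prop:up} and Lemma~\ref{lem:ker}, both $\sup_y[f(y)+|y|/2]$ and $\sup_{|y|\le2}|f(y)|$ have bounded moments. Take the Ces\`aro limit in \eqref{eq:add} with $\theta'=\theta+a\delta$. By these bounds and \eqref{eq:B}, the maximum there can be restricted to a bounded range of $y$ with small error. So Proposition~\ref{prop:BM} gives
\begin{equation}\label{eq:P}
t\phi(a\delta)/\sigma=P(a)+o(1)\qquad\text{as }\delta\downarrow0 .
\end{equation}

We claim that $|P'''|\le C$. Let $S_k$ be the supremum restricted to $|y|\le2^k$. By the Cameron--Martin formula on $[-2^{k+1},2^{k+1}]$, the third derivative of $\E(S_{k+1}-S_k)$ in $a$ is at most $C2^{3k/2}\|S_{k+1}-S_k\|_2$. The moment bounds make this norm at most $C2^{-2k}$. Treat $\E S_0$ in the same way and sum over $k$.

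We also claim that $P''(0)\ge c$. The derivative $P'(a)$ is the mean of the maximizer. Let $\psi(y)=\max(-2,\min(y,2))$. Write $W=W_0+g\psi$, where $g$ is Gaussian with variance of order one and independent of $W_0$. The maximizer $Y(g)$ of $f+W_0+g\psi$ is nondecreasing in $g$. For a large constant $s$, with probability at least $1/2$ we have $Y(s)\ge1$ and $Y(-s)\le-1$. Since $y-\psi(y)$ is nondecreasing, for $0<a\le1/4$
\[
P'(a)-P'(-a)\ge\E\big[Y(g+a)-Y(g-a)\big]\ge ca .
\]

By \eqref{eq:P}, for each fixed small $\eps$,
\[
t\Delta(\theta,\eps\delta)/\sigma=P''(0)\eps^2(1+O(\eps))+o(1).
\]
Take the ratio of this formula at $A\eps$ and at $\eps$. Let $\delta\downarrow0$ and then $\eps\downarrow0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:KPZ}}

The function $\lambda'$ is a homeomorphism from $(-1,1)$ onto $\RR$. Choose $\theta$ with $\lambda'(\theta)=v$. Define $\delta$ by $\tau(\theta,\delta)=n$, and put $\sigma_n=1/\delta$. By Proposition~\ref{prop:curv}, $\tau(\theta,\cdot)$ is regularly varying of index $-3$. So $\sigma_n$ is regularly varying of index $1/3$.

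Write $\tT=\tT(\bo,\bz_n)$. Lemma~\ref{lem:ker} gives $\|\tT\|_p\le C\sigma_n$. In particular $G(v)=\lambda(\theta)-\theta v$, and $\tT=T(\bo,\bz_n)-nG(v)+O(1)$. So $G$ is $C^1$ with $G'(v)=-\theta$. By \eqref{eq:doub} and Proposition~\ref{prop:curv}, $|\lambda'(\theta\pm a)-v|=a^{1+o(1)}$. This gives the claim about the second difference of $G$.

Lemmas~\ref{lem:bar} and~\ref{lem:steer} give $\E\tT\le-c\sigma_n$. By Corollary~\ref{cor:bar},
\begin{equation}\label{eq:spread}
\PP(\tT\ge-C\sigma_n)\ge1/2,\qquad\PP(\tT\le-(C+1)\sigma_n)\ge c .
\end{equation}
This proves the claims about the mean and the variance.

Splitting the geodesic at a vertex and using Proposition~\ref{prop:reg} gives $\E\mathcal W_n\le C\sigma_n^2$. For the lower bound, let $\tT'$ be $\tT$ with both endpoints shifted horizontally by $3\eps\sigma_n^2$. By Lemmas~\ref{lem:sand} and~\ref{lem:steer}, $\PP(|\tT-\tT'|\ge\sigma_n)$ is as small as we like when $\eps$ is small and $n$ is large. Outside an event of probability $2\PP(\mathcal W_n\ge\eps\sigma_n^2)$, the variables $\tT$ and $\tT'$ equal passage times in two disjoint strips, and these are independent. By \eqref{eq:spread}, $\PP(\mathcal W_n\ge\eps\sigma_n^2)\ge c$ for a small fixed $\eps$. \qed

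\subsection{Proof of Theorem~\ref{thm:BM}}

Let $\theta$ and $\delta=n^{-1/3+o(1)}$ be as above, and let $N\ge\max(n,L^{K_0})$. By reflection and $G'(v)=-\theta$, it is enough to treat the increments of $x\mapsto T^\theta((x,0),\bz_n)$ on $[-AL,AL]$ for fixed $A$.

Put $a=n^{\eps/4}\delta$. By Lemma~\ref{lem:steer} and the ordering of geodesics, the hypotheses of Lemma~\ref{lem:sand} hold throughout this interval with probability $1-o(1)$. So these increments lie between those of $H^{\theta-a}_N(x,0)-ax$ and $H_N^{\theta+a}(x,0)+ax$. The increments of $H_N^\theta(x,0)$ lie between the same two. The difference of the two bounding processes is nondecreasing, and its mean increment over the interval is $4AaL=o(\sqrt L)$. The theorem now follows from Proposition~\ref{prop:BM}. \qed

\end{document}
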